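\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\tM}{\tilde M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The Milnor conjecture in dimension four]{The Milnor Conjecture in Dimension Four\\ Fails Only for Torsion Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^4,g)$ be complete with $\Ric\ge0$. We prove that $\pi_1(M)$ has a finite index subgroup isomorphic either to $\dZ^k$ or to a subgroup of $\dQ/\dZ$. In particular, the Milnor conjecture holds in dimension four as soon as $\pi_1(M)$ contains an element of infinite order. This is false without that assumption, and it is false in every higher dimension.

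The known counterexamples untwist the action of the fundamental group infinitely many times. The main new point is that in dimension four an element of infinite order can only undergo a finite total amount of twisting.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves the following structure theorem for fundamental groups in dimension four:

\begin{theorem}\label{t:main}
Let $(M^4,g)$ be a complete connected Riemannian manifold with $\Ric\ge0$.
\begin{enumerate}
\item If $\pi_1(M)$ contains an element of infinite order, then it is finitely generated, and it has a finite index subgroup isomorphic to $\dZ^k$.
\item Otherwise $\pi_1(M)$ has a finite index subgroup isomorphic to a subgroup of $\dQ/\dZ$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus $\pi_1(M^4)$ is always virtually abelian. It is finitely generated if it is torsion-free, if $M$ is aspherical, or if $b_1(M)>0$. The groups $\dQ$, $\dZ[1/2]$ and $(\dQ/\dZ)^2$ do not occur.
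\end{remark}

\begin{remark}
Wu and Yan \cite{WY} built a complete $M^4$ with $\Ric>0$ whose fundamental group is the Pr\"ufer group $\dZ[1/2]/\dZ$, so the hypothesis in (1) is needed. The products $M^4\times T^{n-4}$ show that (1) fails for every $n\ge5$.
\end{remark}

Milnor \cite{Milnor} conjectured that $\Ric\ge0$ forces $\pi_1$ to be finitely generated. This is true up to dimension three, see \cite{Liu,Pan}. Bru\`e, Naber and Semola found counterexamples in dimensions seven \cite{BNS7} and six \cite{BNS6}, and Wu and Yan \cite{WY} in dimensions five and four. In all of these the group is a subgroup of $\dQ/\dZ$. Theorem \ref{t:main} says that in the first dimension where the conjecture fails, no other kind of group is possible. In particular it rules out $\dZ[1/2]$, the group of the dyadic solenoid complement, which Shen and Sormani \cite{SS} discussed as a possible source of counterexamples.

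Two earlier positive results will be used. Huang and Huang \cite[Theorem A]{HH} proved that $\pi_1(M^4)$ is finitely generated if the universal cover $\tM$ has Euclidean volume growth. Cucinotta, Magnabosco and Semola \cite{CMS} proved that if $\pi_1(M^n)$ contains $\dZ^{n-2}$ then $\tM$ splits off $\dR^{n-2}$. What remains is the case of a collapsed universal cover and a group of rank at most one, which is where the example of \cite{WY} lives.

Let us explain the mechanism behind (1). Each stage of the constructions in \cite{BNS7,BNS6,WY} adds a generator which acts by a rotation, and that rotation must be undone before the next generator can be added. Suppose an element $z$ of infinite order translates by $\ell$ and rotates a circle of length $w\gg\ell$. We show that its angle of rotation changes by at most $C\ell/w$ across one dyadic scale. The Bochner formula for the harmonic form dual to $z$ makes the numbers $\ell/w$ summable over all dyadic scales. Hence only a finite amount of untwisting is available.

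To reach this picture without any symmetry assumption we analyze the tangent cones at infinity of suitable covers of $M$. They have dimension at most two, so the recent theorem of Bru\`e and Deng \cite{BD} that such spaces are surfaces applies. We also rely on the H\"older continuity theorem of Colding and Naber \cite{CN}. Several arguments adapt Anderson's counting of sheets \cite{Anderson}, the rescaling method of Kapovitch and Wilking \cite{KW}, and Pan's critical rescaling \cite{Pan}.

Theorem \ref{t:main} does not decide which subgroups of $\dQ/\dZ$ occur, a problem raised in \cite{WY}. The first open case is the following.

\begin{question}
Can $\dZ[1/p]/\dZ$ with $p$ odd be the fundamental group of a complete $M^4$ with $\Ric\ge0$?
\end{question}

The natural extension of (1) to higher dimensions would be a positive answer to:

\begin{question}
Let $M^n$ be complete with $\Ric\ge0$ and $\dZ^{n-3}\le\pi_1(M)$. Is $\pi_1(M)$ finitely generated?
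\end{question}

Section \ref{s:steps} reduces Theorem \ref{t:main} to four statements. Section \ref{s:prelim} collects preliminary material, and Sections \ref{s:interior}--\ref{s:twisting} prove the four statements in order.

\section{The Main Steps for Theorem \ref{t:main}}\label{s:steps}

\subsection{Reduction to abelian groups}

By \cite{KW}, $\pi_1(M)$ is virtually nilpotent, and its finitely generated subgroups need a bounded number of generators. If it contains $\dZ^2$, then $\tM$ is the product of $\dR^2$ and a surface by \cite{CMS}. In that case $M$ has nonnegative sectional curvature, and $\pi_1(M)$ is virtually $\dZ^k$ by \cite{CG}. We therefore assume that $\pi_1(M)$ contains no $\dZ^2$. If it is finitely generated, it is then finite or virtually $\dZ$.

\begin{theorem}\label{t:abelian}
Let $\Gamma\le\pi_1(M)$ be abelian, infinitely generated and orientation preserving. Then $\Gamma$ is torsion, and it contains $\dZ_k^2$ for only finitely many $k$.
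\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main} given Theorem \ref{t:abelian}]
Let $P\le\pi_1(M)$ be a nilpotent, orientation preserving subgroup of finite index, and suppose it is infinitely generated. By Mal'cev's theorem, as in \cite{Wilking}, it has an infinitely generated abelian subgroup. So the torsion subgroup $T$ of $P$ is infinite.

The intersection $Z$ of $T$ with the center of $P$ is infinite too. Otherwise the upper central series would show that $T$ has finite exponent, and the bound on generators would make $T$ finite. Applying Theorem \ref{t:abelian} to $\langle g\rangle Z$ for each $g\in P$ gives $P=T$.

Thus $P$ is the direct sum of its Sylow subgroups. By Theorem \ref{t:abelian} almost all of them contain no $\dZ_p^2$, and so are locally cyclic. Each of the others is a nilpotent $p$-group of finite rank, hence a finite extension of $(\dZ[1/p]/\dZ)^a$, and $a\le1$. So $P$ is virtually a locally cyclic torsion group, that is, virtually a subgroup of $\dQ/\dZ$.
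\end{proof}

\subsection{The branching cone}\label{ss:cone}

For the rest of the paper we assume that $\Gamma$ contradicts Theorem \ref{t:abelian}. By \cite{HH}, $\tM$ does not have Euclidean volume growth. After passing to a finite index subgroup, we can choose subgroups $H_i\le\Gamma$ as in one of the following cases:
\begin{itemize}
\item[(A1)] $\Gamma$ has rank one and infinite torsion, and $H_i\cong\dZ\times\dZ_k$ is a fixed subgroup with $k\ge20$.
\item[(A2)] $\Gamma$ is torsion, and $H_i\cong\dZ_{k_i}^2$, where $k_i\to\infty$ are multiples of a fixed $k\ge20$.
\item[(B)] $\Gamma\le\dQ$, and $H_i=\langle z\rangle$ for any fixed nontrivial $z\in\Gamma$.
\end{itemize}
Fix $\tilde p\in\tM$ and let $(N_i,p_i)=(\tM,\tilde p)/H_i$. Choose $a_i\to\infty$ so that the generators of $H_i$ move $\tilde p$ by $o(a_i)$. A \emph{cone} is a subsequential pointed limit of $(r_i^{-1}N_i,p_i)$ with $r_i\ge a_i$. In cases (A1) and (B) these are just the tangent cones at infinity of a fixed manifold $N$.

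The group $\Gamma/H_i$ is an infinite torsion group. It is an increasing union of finite groups $F_{i,j}$, and $R_{i,j}=\diam(F_{i,j}\,p_i)\to\infty$ as $j\to\infty$. Letting first $j\to\infty$ and then $i\to\infty$ along subsequences, we obtain
\[
(R_{i,j}^{-1}N_i,\,p_i,\,F_{i,j})\to(X,x,F),\qquad \diam(Fx)=1 ,
\]
where $F$ is compact and abelian. We call this the \emph{branching cone}.

\subsection{The four steps}

\begin{proposition}[Step 1: The shape of the branching cone]\label{p:step1}
Every cone has dimension at most two. The branching cone is homeomorphic to a half-plane, a strip or a half-cylinder, and $F$ does not exchange its ends. In case (B), no cone is a surface whose base point is an interior point.
\end{proposition}

\begin{proposition}[Step 2: Torsion and boundary]\label{p:step2}
In cases (A1) and (A2), no cone is a surface with nonempty boundary.
\end{proposition}

These two statements rule out (A1) and (A2).

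\begin{proposition}[Step 3: Thin ends]\label{p:step3}
In case (B), no cone is a half-cylinder.
\end{proposition}

Compact group actions on these surfaces are conjugate to linear ones. So in case (B) the branching cone is a half-plane or a strip, and $F$ is generated by a reflection whose fixed curve separates $X$. The last step is the heart of the paper.

\begin{theorem}[Step 4: Finite twisting]\label{t:step4}
In case (B), $F$ is not generated by such a reflection.
\end{theorem}

Together the four steps prove Theorem \ref{t:abelian}, and hence Theorem \ref{t:main}.

\section{Preliminaries on Equivariant Limits}\label{s:prelim}

Manifolds in this section are complete with $\Ric\ge0$. Limits are pointed, equivariant when groups are present, and taken along subsequences. We write $a_i\ll b_i$ for $a_i/b_i\to0$, and $\lesssim$, $\asymp$ for bounds up to constants. A \emph{slow blow-up} is a diagonal sequence converging to a tangent cone of a given limit.

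\subsection{Limit spaces}\label{ss:facts}

Dimension always means essential dimension. We use the following results freely.
\begin{enumerate}
\item The splitting theorem and its version for harmonic maps \cite{CC,Gigli}. Dimension is lower semicontinuous \cite{Kitabeppu}. A limit of $4$-manifolds has dimension four exactly when it is noncollapsed. It then has no boundary, and over compact smooth regions the convergence is realized by homeomorphisms \cite{CC}.
\item Isometry groups of limits are Lie groups, and almost every pair of points is joined by a geodesic consisting of regular points \cite{CN}.
\item If closed groups $\dZ^k$ have generators whose displacement at the base point tends to zero, then the limit group contains a closed $\dR^k$ \cite[Section 2.1]{CMS}.
\item If the unit ball of a noncollapsed limit has volume at least $c$, then every nontrivial group of isometries moves some point of that ball by more than $\epsilon_0(c)>0$ \cite{PR}. If the dimension does not drop along a convergent sequence of limit spaces, then groups converging to the trivial group are eventually trivial \cite{SZ}.
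\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.1 and Lemma 3.1]{CN}}]\label{t:CN}
Let $\sigma:[0,1]\to N^n$ be a unit speed minimizing geodesic, $a,b\in[\delta,1-\delta]$ and $r\le r_0(n,\delta)$. Then, with $C=C(n,\delta)$ and $\alpha(n)>0$,
\[
\Vol\, B_r(\sigma(a))\le C\,\Vol\, B_r(\sigma(b)),\qquad d_{GH}\big(B_r(\sigma(a)),B_r(\sigma(b))\big)\le Cr|a-b|^{\alpha(n)}.
\]
\end{theorem}

\begin{lemma}\label{l:list}
A noncompact limit of dimension at most two is homeomorphic to a ray, line, strip, cylinder, open M\"obius band, half-plane, half-cylinder or plane. The strip, the cylinder and the M\"obius band are flat.
\end{lemma}

\begin{proof}
By \cite{KL} and \cite{BD} the space is a topological manifold of dimension one or two, possibly with boundary. Its universal cover is $\mathrm{RCD}(0,n)$ by \cite{MW}. Its fundamental group is free and of polynomial growth, hence trivial or $\dZ$. By the splitting theorem every cover has at most two ends, and a cover with two ends is the product of $\dR$ and a compact space. This leaves the stated list.
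\end{proof}

\subsection{Coarse classes and necks}\label{ss:coarse}

Let $N_i\to X$, and let $\omega_i$ be degree one cohomology classes on regions converging to an open set $V\subset X$. We call them \emph{coarse} if near each compact subset of $V$ they vanish on all balls of some fixed radius. When $V$ is a manifold, coarse classes are, over compact subsets and for large $i$, pulled back from classes on $V$ which may depend on $i$.

\begin{lemma}\label{l:propagate}
If $\omega\in H^1(B_{10s}(q);\dZ)$ vanishes on $B_{cs}(q)$, then it vanishes on $B_{c's}(q')$ for all $q'\in B_s(q)$, where $c'=c'(n,c)>0$. Hence integral classes which are coarse near one point of a connected $V$ are coarse on $V$.
\end{lemma}

\begin{proof}
Otherwise some loop at $q'$ of length at most $3c's$ has nonzero period. In the cyclic cover defined by $\omega$, each point of $B_s(q)$ then has at least $1/(3c')$ lifts in $B_{4s}(\hat q)$. But $B_{cs}(\hat q)$ projects injectively, so Bishop--Gromov gives $1/(3c')\le(4/c)^n$.
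\end{proof}

Suppose $N_i\to\dR\times Z$ with $Z$ compact. We call the region over $[0,1]\times Z$ a \emph{neck}. The first coordinate gives a map $N_i\to\dR/\dZ$ which is constant off the neck. If $\pi_1(N_i)$ is generated by loops avoiding the neck, then this map lifts to $\dR$, so the neck separates $N_i$.

\subsection{Rescaling at generic points}

Let a group $H$ act isometrically. The \emph{local group} $H(q,r)$ is the subgroup generated by the elements moving $q$ by at most $r$. If $H_i\to H$ and $h_i$ converges to an element of the identity component $H_0$, then $h_i\in H_i(q_i,r)$ for all large $i$, whenever $r>0$ is fixed and $q_i$ converges. So $h_i$ also lies in the local groups of a slow blow-up.

The next lemma is a variant of the rescaling theorem of \cite{KW}.

\begin{lemma}\label{l:zoom}
Let $(N_i^4,p_i)\to(\dR^k,0)$ with $k\le3$, and let $\Phi_i:B_4(p_i)\to\dR^k$ be harmonic maps converging to the identity. Let $S_i\subset B_1(p_i)$ have relative volume bounded below. Then there are $q_i\in S_i$ and $\lambda_i\to0$ such that:
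\begin{enumerate}
\item At $q_i$ and scale $\lambda_i$ the limit is $\dR^k\times Z$, with $Z$ compact and not a point, and $\Phi_i$ rescales to the projection. At scales $\lambda_i\ll\mu_i\le1$ the limit is $\dR^k$.
\item $d(q_i,\cdot)\le\lambda_i+2|\Phi_i-\Phi_i(q_i)|$ on $B_1(q_i)$.
\item $S_i$ has relative volume bounded below in $B_{\lambda_i}(q_i)$, and $\Vol\,B_{\lambda_i}(q_i)\gtrsim\lambda_i^k\,\Vol\,B_1(p_i)$.
\item In any normal covers, the local groups over $q_i$ of radius $1$ are generated by elements of displacement $O(\lambda_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the maximal inequality we can choose $q_i\in S_i$ so that, on every $B_r(q_i)$ with $r\le1$, the map $\Phi_i$ is $o(1)$-splitting and $S_i$ has relative volume bounded below. By the Besicovitch covering theorem in $\dR^k$ we can also require that $\Phi_i^{-1}(B_r(\Phi_i(q_i)))$ has relative volume $\gtrsim r^k$ for all $r\le1$.

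Let $\lambda_i$ be the largest $r\le1$ for which some $q'$ satisfies $d(q_i,q')=r$ and $|\Phi_i(q')-\Phi_i(q_i)|\le r/2$. It exists because $d\Phi_i$ has a kernel. Items (1)--(3) follow.

At a scale $\mu_i\gg\lambda_i$ the covers converge to a product $\dR^k\times\hat Z$ in which the orbit is the geodesic space $\hat Z$. So an element of displacement $\mu_i$ is a product of elements of smaller displacement, which gives (4).
\end{proof}

\subsection{Limits of cyclic groups}

\begin{lemma}\label{l:cyclic}
Let $H_i$ be nontrivial closed subgroups of $\dR$ which act properly and converge to $H$. Let $H'\cong\dR\times K$, with $K$ compact, be an open subgroup of $H$. Assume that $H_i$ is generated by elements whose limits lie in a compact subset of $H'$.
\begin{enumerate}
\item There are $n_i>0$ such that a sequence $h_i\in H_i$ is precompact with limits in $H'$ if and only if $|h_i|\lesssim n_i$. In particular, for each integer $m\ge1$ the limit of $mH_i$ meets $H'$ in $mH'$.
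\item Suppose $H'=H$, and $H_i=\dZ$ is a group of deck transformations. Then over any fixed ball of the quotient there are harmonic functions $u_i$ with $|\nabla u_i|\lesssim1$ and $u_i\circ h=u_i+h/n_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g_i\to g$, where $g$ generates a cocompact subgroup of $H'$, and put $n_i=|g_i|$. Let $U_i\subset H_i$ be the symmetric compact set of elements close to a large compact subset of $H'$. Then $U_i$ generates $H_i$, and
\[
U_i+U_i\subset U_i+\{-C,\dots,C\}\,g_i .
\]
Taking maxima gives $\max U_i\le Cn_i$. The inclusion also gives $H_i=U_i+\dZ g_i$. These two facts prove (1).

(2) Let $\varphi$ be a Lipschitz cutoff function on a large ball. By (1), the function
\[
\frac{\sum_h (h/n_i)\,\varphi\circ h^{-1}}{\sum_h\varphi\circ h^{-1}}
\]
is uniformly Lipschitz, and it has the required equivariance. Solve the Dirichlet problem on a domain of the quotient with these boundary values, and apply the gradient estimate.
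\end{proof}

Suppose in (2) that the limit is $\dR^k\times\dR$, with $H_0$ translating the last factor. We may subtract from $u_i$ an invariant harmonic function and multiply by a constant so that $u_i$ converges to the last coordinate. Note also that the number of elements of $H_i$ with displacement at most one is $\asymp n_i$.

\section{The Shape of the Branching Cone}\label{s:interior}

The goal of this section is to prove Proposition \ref{p:step1}.

\begin{lemma}\label{l:dimension}
Let $X'=Y/H$ be a cone, where $(Y,y,H)$ is the corresponding limit of $(\tM,\tilde p,H_i)$. Then $\dim X'\le2$. If equality holds in case (B), then $H_0\cong\dR$.
\end{lemma}

\begin{proof}
We know that $\dim Y\le3$. In cases (A1) and (B), $H$ contains a closed $\dR$. Over a regular point of $X'$, every tangent cone of $Y$ is therefore $\dR^{\dim X'}\times\hat Z$, where the blown-up orbit $\hat Z$ is noncompact. So $\dim X'\le2$.

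If equality holds then $\hat Z=\dR$, and the orbit is a curve by the Reifenberg theorem \cite{CC}. The maximal torus of $H_0$ then fixes a dense set, so it is trivial.

In case (A2) the group $H$ is compact. The local groups in a slow blow-up contain $mH_i$, where $m=|H/H_0|$, so they are not cyclic. If $\dim X'=3$, then Lemma \ref{l:zoom} at a regular point produces the noncollapsed limit $\dR^3\times S^1$, and item (4) shows that they are cyclic.
\end{proof}

The main point of this section is that a two-dimensional cone angle cannot open up as the scale increases. This holds in any dimension.

\begin{proposition}\label{p:planes}
Let $(N_i^n,p_i)\to(X,x)$ be complete noncompact manifolds with $\Ric\ge0$, where $X$ is a surface and $x$ is an interior point. Let $b_i\to0$, and assume that all limits at $p_i$ and scales between $b_i$ and $1$ have dimension at most two.

Then every limit $(X',x')$ at a scale $b_i\le r_i\ll1$ is a plane. Moreover, for arbitrarily large $\Lambda$ there is $q\in X'$ with $d(x',q)=\Lambda$ such that no loop in $B_{c\Lambda}(q)$ winds around $x'$. Here $c>0$ depends only on $n$ and $(X,x)$.
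\end{proposition}

\begin{proof}
Rescale so that $B_{100}(x)$ lies in an open disc. Let $\ell$ bound a disc around $x$ inside $B_1(x)$. Fix $y\in\ell$ and let $R=d(x,y)$. Choose $\epsilon<1/100$ so that $B_{5\epsilon R}(y)$ lies in a disc which misses $x$. Let $\ell_i\to\ell$, $y_i\to y$ and $B_i=B_{4\epsilon R}(y_i)$.

Call a class $\omega\in H^1(B_{10}(p_i)\setminus\bar B_\rho(p_i);\dZ)$ \emph{$\rho$-admissible} if $\omega(\ell_i)=1$ and $\omega|_{B_i}=0$. Pulling back the winding number around $x$ shows that the infimum $\rho_i$ of the possible radii $\rho$ tends to zero.

By Lemma \ref{l:propagate}, a class on all of $B_{10}(p_i)$ which vanishes on $B_i$ is coarse, and so vanishes on $\ell_i$. Therefore
\begin{equation}\label{e:noext}
\text{no class on $B_{10}(p_i)$ has period one on $\ell_i$ and vanishes on $B_i$.}
\end{equation}
In the same way, a class on $N_i$ which vanishes on $B_i$ vanishes on $B_{10}(p_i)$.

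\medskip
{\bf Claim:} If $\omega$ is $\rho$-admissible and $5\rho\le r\le R/2$, then $\omega$ vanishes on $B_{2cr}(q)$ for some $q$ at distance $r$ from $p_i$ on a minimizing geodesic from $p_i$ to $B_i$.
\medskip

Write $|a|=d(p_i,a)$, and cover $\partial B_r(p_i)$ by $C(n)$ closed balls of radius $r/100$. There is a compact set $S\subset\bar B_{\epsilon R}(y_i)$ with $\Vol\,S\ge c(n)\Vol\,B_i$ whose points are joined to $p_i$ by minimizing geodesics crossing $\partial B_r(p_i)$ in one and the same ball. Fix $a_0\in S$, and let $q$ be the crossing point of its geodesic.

Suppose that $\omega\ne0$ on $B_{2cr}(q)$, with $c=1/(12K)$. Then some loop at $q$ of length at most $r/(2K)$ has nonzero period. For $a\in S$, travel from $a_0$ to $q$, go around this loop $j\le K$ times, and continue out along the geodesic to $a$. These $K+1$ paths have length at most $|a_0|+|a|-r$, and their lifts to the cyclic cover defined by $\omega$ have distinct endpoints.

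Every path from $a_0$ to $a$ of such length stays in $B_3(p_i)\setminus B_{2\rho}(p_i)$. So all these endpoints are joined to the lift $\hat a_0$ by minimizing geodesics of the cover. Contract them toward $\hat a_0$ by the factor $\epsilon$. The image lies in a single sheet over $B_i$, and Bishop--Gromov gives
\[
\epsilon^n(K+1)\,\Vol\,S\le\Vol\,B_i .
\]
This is false for $K=K(n,\epsilon)$ large, which proves the Claim.

\medskip
Now let $\max\{b_i,\rho_i\}\le r_i\ll1$, let $\omega_i$ be $2r_i$-admissible, and let $(X',x')$ be the limit at scale $r_i$. The Claim with $r=\Lambda r_i$ gives points $q_\Lambda\in X'$, and infinitely many of them lie in one end. By Lemma \ref{l:propagate}, $\omega_i$ is coarse on that end. Using Lemma \ref{l:list}, choose a collar $A$ outside $B_3(x')$ which cuts off this end. It is an interval, a rectangle or an annulus. Let $A_i\subset N_i$ be the corresponding region.

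The collar coordinate gives a map $N_i\to\dR/\dZ$ which is constant off $A_i$. Its class vanishes on $B_i$, so on $B_{10}(p_i)$ it lifts to a real function $f_i$ vanishing on $B_{2r_i}(p_i)$. Following the geodesics of the Claim, we see that $f_i=1$ on $B_i\cup\ell_i$. We may therefore keep $\omega_i$ on $\{f_i>1/2\}$ and replace it on the other side by any class which agrees with it on $A_i$.

For a ray, line, strip or half-plane, $\omega_i$ vanishes on $A_i$. The same holds for a cylinder or a M\"obius band, since $B_{c\Lambda}(q_\Lambda)$ contains a cross section of the end. In these cases we extend by zero and contradict \eqref{e:noext}. For a half-cylinder every class on $A$ extends over $X'$, which again contradicts \eqref{e:noext}.

So $X'$ is a plane, and on the end $\omega_i$ is a multiple of the winding number around $x'$. The multiple is nonzero by \eqref{e:noext}, which gives the statement about $B_{c\Lambda}(q_\Lambda)$. Finally, extending by that multiple of the winding number produces an $r_i/2$-admissible class. So $r_i=\rho_i$ is impossible. Hence $\rho_i<b_i$ for large $i$, and the argument applies to every $r_i\ge b_i$.
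\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step1}]
Suppose first that $F$ exchanges two ends of $X$. A neck beyond $Fx$ separates $N_i$, and so does its image on the other end. An isometry exchanges their outer sides, so both sides are unbounded. Then $N_i$ is the product of $\dR$ and a compact manifold, and $\Gamma/H_i$ is finitely generated, which is false. Since $F$ is nontrivial, $X$ is neither a ray nor a line.

Suppose next that $x$ is an interior point. For each $i$ choose groups $F_i^1\le F_i^2\le F^3_i$ among the $F_{i,j}$, with scales $a_i\ll R_i^1\ll R_i^2\ll R_i^3$, each giving the limit $(X,x,F)$. Proposition \ref{p:planes} shows that $X$ is a plane.

At scale $R_i^3$ the limit of $F_i^2$ fixes $x$ and commutes with $F$, so it fixes at least two points. It thus has order at most two. Hence a subgroup $K_i\le F_i^2$ of index at most two converges to the trivial group at this scale. We have $\diam(K_ip_i)\ge R_i^1/10$. Otherwise $F_i^2p_i$ would consist of two far apart clusters of diameter less than $R^1_i/10$, and could not contain $F_i^1p_i$.

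Let $c<1$ be the constant of Proposition \ref{p:planes}. Let $s_i\le R_i^3$ be the largest radius such that $K_i$ moves some point of $\bar B_{s_i}(p_i)$ by $cs_i/2$. Then $R_i^1/10\le s_i\ll R_i^3$. At scale $s_i$ we get a limit $(X',x',K)$ with $K$ nontrivial, and
\[
d(q,\kappa q)\le\tfrac c2\,d(x',q)\qquad\text{for }\kappa\in K,\ d(x',q)\ge1 .
\]
Apply Proposition \ref{p:planes} to $N_i$ and to $N_i/K_i$, both of which converge to $X$ at scale $R_i^3$. It shows that $X'$ and $X'/K$ are planes, so $K$ is a finite group of rotations. For every distant $q$ and $\kappa\ne1$, a geodesic from $q$ to $\kappa q$ projects to a loop which winds around the base point of $X'/K$. This contradicts the second conclusion of Proposition \ref{p:planes}.

So $x$ is a boundary point, and Lemma \ref{l:list} gives the three possible shapes. Finally, suppose in case (B) that some cone has an interior base point. Then all cones are planes by Proposition \ref{p:planes}, including the branching cone, which we have just excluded.
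\end{proof}

\section{Torsion and Boundary}\label{s:torsion}

The idea of Step 2 is that the generic fiber over a surface with boundary is null homologous, while a large $\dZ_k^2$ forces it to be an essential torus.

\begin{proof}[Proof of Proposition \ref{p:step2}]
Let $N_i\to X'$ after rescaling, where $X'$ is a surface with boundary. Let $\hat N_i\to N_i$ be the cover given by a surjection $H_i\to A=\dZ_k^2$. Its limit $\hat X$ is a surface, on which $A$ acts with a fixed point and with quotient $X'$.

If the image of $A$ had order greater than four, it would be a group of rotations about an interior point. By Lemma \ref{l:list}, $\hat X$ and $X'$ would then be planes. So the kernel $A'$ of the action has index at most four, and it contains $\dZ_{k'}^2$ for some $k'\ge5$. Any two generators $e_1,e_2$ of $A'$ satisfy
\begin{equation}\label{e:det}
\det(e_1,e_2)\neq0\quad\text{in }\dZ_k .
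\end{equation}

Blow up slowly at a regular point over which $A/A'$ acts freely, and apply Lemma \ref{l:zoom} with harmonic coordinates $\Phi_i$. Let $[\Sigma_i]\in H_2(N_i;\dZ)$ be the class of a regular fiber of $\Phi_i$. Its Poincar\'e dual is pulled back from $H^2_c(X';\dZ)$, which vanishes because $X'$ has boundary. Since the blow-up is slow, $[\Sigma_i]=0$ for large $i$.

At scale $\lambda_i$ the limit of $N_i$ is $\dR^2\times Z$. By Lemma \ref{l:zoom}(4) the limit of $\hat N_i$ is $\dR^2\times\hat Z$, where $Z=\hat Z/A'$. There are two cases.

Suppose $\dim Z=2$. Then $\hat Z$ is a closed surface of nonnegative curvature \cite{LS}, and $A'$ acts effectively by volume convergence. Since $k'\ge5$, the surface is a flat torus and $A'$ acts by translations. So $\Sigma_i$ is homologous to a torus whose fundamental group maps onto $A'$. By \eqref{e:det}, the cup product of the two coordinate characters of $A$ is nonzero on $\Sigma_i$. This is a contradiction.

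Suppose $\dim Z=1$. Apply Lemma \ref{l:zoom} again, at a generic point of $\dR^2\times Z$. The new limit is $\dR^3\times S^1$, and the class $e_2\in A$ of this circle generates the kernel of the action of $A'$ on $\hat Z$. The image of $A'$ therefore has order at least five. So $\hat Z$ is a circle, $A'$ acts by rotations, and $Z$ is a circle.

Let $e_1\in A'$ be the class of a loop going once around $Z$. Choose coordinates $\chi_1,\chi_2:A\to\dZ_k$ with $\chi_1(e_2)=0$. Near $\Sigma_i$ the class $\chi_1$ is coarse, and it equals $\chi_1(e_1)$ times the pullback of the generator of $H^1(Z)$. The fiber of the map to $\dR^2\times Z$ is homologous to the circle representing $e_2$. Hence
\[
\langle\chi_1\cup\chi_2,[\Sigma_i]\rangle=\pm\chi_1(e_1)\chi_2(e_2)=\pm\det(e_1,e_2)\ne0,
\]
which is again a contradiction.
\end{proof}

\section{Thin Ends}\label{s:thin}

From now on we are in case (B), and $(N,p)=(\tM,\tilde p)/\langle z\rangle$. We study the scales at which $N$ looks one-dimensional. We show that once the cross section there is a flat torus, it can never open up again.

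Fix a ray $\gamma$ from $p$, a lift $\tilde\gamma$, and a small universal $\epsilon_1>0$. Define
\begin{align*}
D(t)&=\sup\{s\le t:\ d(q,\gamma)\ge s/3\text{ for some }q\in\partial B_s(\gamma(t))\},\\
E(t)&=\sup\{s\le D(t):\ d_{GH}(B_s(\tilde\gamma(t)),B_s(0^2))\ge\epsilon_1s\}.
\end{align*}
Both functions are locally bounded away from zero. Call a sequence $t_i\to\infty$ \emph{thin} if $D(t_i)\ll t_i$. Since surfaces have no local cut points, this means exactly that the cones at scale $t_i$ are one-dimensional.

Along a thin sequence, the limit of $N$ at $\gamma(t_i)$ and scale $D=D(t_i)$ is $\dR\times Z$, where $Z$ is not a point and $\diam\,Z\le2$. At scales $D\ll\mu\ll t_i$ the limit is $\dR$.

\begin{lemma}\label{l:types}
Along a thin sequence, the limit of $\tM$ at $\tilde\gamma(t_i)$ and scale $E=E(t_i)$ is $\dR^2\times S$, of one of two types:
\begin{itemize}
\item \emph{spherical}: $S$ is a compact interval or a topological two-sphere;
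\item \emph{toral}: $S=\dR^a\times T^b$ is flat and not a point.
\end{itemize}
The limits of each type form a compact family. In the spherical case, the limit at scale $D$ is spherical or $\dR^2$, and the limit at any scale $D\ll\mu\ll t_i$ is $\dR^2$.
\end{lemma}

\begin{proof}
At scale $t_i$ the element $z$ converges to an isometry with a fixed point. So a fixed power of $z$ lies in the local groups of a slow blow-up. As in Lemma \ref{l:zoom}(4), no new generators appear at scales $D\ll\mu\ll t_i$. Hence the limit of $\tM$ at scale $D$ is $\dR\times\tilde Z$, where $\tilde Z$ is noncompact and has a cocompact abelian group of isometries. By the splitting theorem $\tilde Z=\dR^j\times Z'$, with $j\ge1$ and $Z'$ compact.

If $E\ll D$, then the limit at scale $E$ is the product of $\dR$ and a space which is close to a line at all large scales. That space has two ends, so it splits too.

In both cases we get $\dR^2\times S$, where $S$ is the product of a Euclidean space and a compact space, and is not a point. If $\dim S=2$ the limit is noncollapsed, so $S$ is an orientable surface without boundary and of nonnegative curvature \cite{LS}. This gives the two types.

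In the spherical case $\diam\,S$ is uniformly bounded. Indeed, a compact abelian group acting on an interval or a sphere has an orbit with at most two points, so $E\cdot\diam\,S\le10D$. The ball of radius $E\cdot\diam\,S/10$ is not close to a disc, so this radius is at most $E$. A torus is not a limit of simply connected spaces of bounded diameter, so both families are compact.

Finally, every limit at a scale $D\ll\mu\ll t_i$ is the product of $\dR$ and an orbit of an abelian group, so it is a flat $\dR^a\times T^b$. In the spherical case $j=1$, so $\tM$ is close to $\dR^2$ at large multiples of $D$. If it first became $\epsilon_1$-far from $\dR^2$ at some larger scale $\mu\ll t_i$, the flat limit there would be close to $\dR^2$ at all smaller scales. It would then equal $\dR^2$, which is absurd.
\end{proof}

\begin{lemma}\label{l:notoral}
No thin sequence has a toral limit.
\end{lemma}

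\begin{proof}
By Lemma \ref{l:types} there is $\delta_0>0$ such that for each large $t$ with $D(t)\le\delta_0t$, the space $(E(t)^{-1}\tM,\tilde\gamma(t))$ is close to exactly one of the two families. This assigns a type to $t$.

For $\delta_0$ small the type is locally constant. Otherwise there are thin sequences $t_i,t_i'$ of different types with $|t_i-t_i'|$ as small as we like. The limits $\dR\times Z$ and $\dR^2\times S$ are far from $\dR$ and $\dR^2$, respectively, at all small scales. This forces $D(t_i)\asymp D(t'_i)$ and then $E(t_i)\asymp E(t_i')$. So the two limits differ by a scaling, and have the same type.

Now suppose $t_i$ is thin and toral. The branching cone is two-dimensional, so for each small $\delta<\delta_0$ there is a first $T_i>t_i$ with $D(T_i)\ge\delta T_i$. The cone $(X_\delta,x_\delta)=(Y,y)/H$ at scale $T_i$ is two-dimensional, so $T_i\gg t_i$. All $t\in[t_i,T_i)$ are toral.

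By Lemma \ref{l:dimension}, $H_0\cong\dR$. Apply Lemma \ref{l:cyclic} with $H'=H_0H_y$, where $H_y$ is the isotropy group. For $m=|H'/H_0|$ it shows that, near its base point, $X'_\delta=Y/H_0$ is isometric to a cone of $\tM/\langle z^m\rangle$. By Proposition \ref{p:step1} for $z$ and for $z^m$, the base points of $X_\delta$ and $X_\delta'$ are boundary points.

Choose $\tau>0$ so small that, in both surfaces, the ball of radius $2\tau$ about the base point lies in a half-disc chart. We can arrange that $D(\tau T_i)\asymp T_i$, by taking $\gamma(\tau)$ to be the nearest point of the limit ray to some point off it. Letting $\delta\to0$ diagonally, we get a thin toral sequence $\tau T_i$. Its limits at scale $D$ are also limits of rescalings of $Y$ and $X_\delta$.

The limit of $\tM$ at this scale has dimension at most three. The limit group has unbounded connected orbits, and the quotient is $\dR\times Z$ with $Z$ not a point. So the limit is $\dR^3$ or $\dR^2\times S^1$.

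In the first case the group acts by translations, so $X_\delta$ rescales to $\dR\times S^1$. In the second case, Lemma \ref{l:cyclic} shows that every element of the limit of the groups $H_0\cong\dR$ is a square. So none of them reflects the circle, and $X'_\delta$ rescales to $\dR\times S^1$.

In either case, for small $\delta$, one of the two half-discs contains a loop in $B_{10D}(\gamma(\tau))$ which is not null homologous in $B_{100D}(\gamma(\tau))$. Every point outside the larger ball can be joined to $\gamma$, and then along $\gamma$ to the base point or to infinity, without meeting the smaller ball. Since the base point lies on the boundary, the loop has winding number zero about all such points. It is then null homologous in the larger ball, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step3}]
Suppose that a cone $X'$ is a half-cylinder. The argument of Lemma \ref{l:dimension}, applied to the universal cover of $X'$, shows that the blow-downs of $X'$ are one-dimensional. Going far out along the limit ray, we find a thin sequence whose limit $\dR\times Z$ at scale $D$ is also a limit of rescalings of $X'$.

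The corresponding necks separate $\partial X'$ from infinity, so they contain essential loops of length $O(D)$. The universal covers of these rescalings therefore converge to $\dR^2$, with an abelian group acting cocompactly on the second factor. Hence $Z$ is a circle.

On the other hand, the limit of $\tM$ at this scale is $\dR^2$ or spherical. The limit of $\langle z\rangle$ has unbounded connected orbits, because it does so already over $X'$. So $Z$ is the quotient of a point, an interval or a sphere by a compact group, and is not a circle.
\end{proof}

We record two more consequences for the next section.

\begin{corollary}\label{c:structure}
Let $X'=Y/H$ be the cone at a scale $t_i\to\infty$.
\begin{enumerate}
\item Over each regular point of $X'$, which we take on $\gamma(0,\infty)$ if $\dim X'=1$, the tangent cones of $Y$ are $\dR^{\dim X'+1}$. Moreover $H\cong\dR\times K$ with $K$ compact.
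\item Let $q_i\in N$ be midpoints of minimizing geodesics of length $\asymp t_i$. Assume they converge to a point other than the base point, which lies on $\gamma$ if $\dim X'=1$. Suppose that at $q_i$ and a scale $s_i\ll t_i$, the limit of $N$ is the product of $\dR$ and a compact space, and the limit of $\tM$ is $\dR^2\times S$. Then $S$ is neither a circle nor a two-torus.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The first statement follows from Lemmas \ref{l:dimension}, \ref{l:types} and \ref{l:notoral}. So some orbit of $H_0$ is a curve, and $H'=H_0H_y\cong\dR\times K$. Lemma \ref{l:cyclic} applies with the same $n_i$ to every subgroup containing $H'$ with finite index, so $H/H'$ is torsion-free. If it were nontrivial, $H$ would contain a closed $\dZ^2$. A blow-down of $(Y,H)$ would then contain a closed $\dR^2$. This is impossible, since the blow-down also lies over a cone.

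(2) The neck at $q_i$ separates $N$, so $X'$ has a cut point and is one-dimensional. Then $\gamma$ crosses the neck, at times which form a thin sequence. We have $D\lesssim s_i$, because $\dR\times Z$ has no cut point. Now apply Lemmas \ref{l:types} and \ref{l:notoral}.
\end{proof}

\section{Finite Twisting}\label{s:twisting}

The goal of this section is to prove Theorem \ref{t:step4}. Suppose that $F$ is generated by a reflection. Let $\Gamma_j\le\Gamma$ be the increasing cyclic groups, and $R_j$ the scales, which produce the branching cone. Thus
\[
(R_j^{-1}\tM,\tilde p,\Gamma_j)\to(Y,y,G).
\]
A geodesic of regular points joining the two sides of the fixed curve meets it at a regular point $x_0\ne x$. By Section \ref{ss:facts}(4) the reflection acts nontrivially on the tangent plane at $x_0$, and so it acts there as a reflection. Hence at a point $y_0\in Y$ over $x_0$, every tangent of $(Y,G)$ is
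\begin{equation}\label{e:mirror}
\big(\dR^3,\ \dR\times\langle\iota\rangle\big),\qquad \iota(x_1,x_2,x_3)=(-x_1,x_2,x_3),
\end{equation}
where $\dR$ translates $x_3$.

Let $e=|G/G_0|$, which is finite, and let $A_j=\{g^{2e}:g\in\Gamma_j\}$. For each fixed radius and all large $j$, every element of $A_j$ is the square of an element of the local group of $\Gamma_j$ near $y_0$. We now replace $z$ by $z^{2e}$, so that $z\in A_j$. The results of Section \ref{s:thin} hold for this choice as well. We order $\Gamma\le\dQ$ so that $z>1$.

\subsection{Outline of the proof}

Near $y_0$ the manifold $\tM$ collapses along circles, and the generator of the local group reverses them. Since $\Gamma$ is abelian, the elements of $A_j$ cannot rotate these circles. We carry this information back along a path to a point which does not depend on $j$. There we find more and more elements of $\Gamma$ with bounded displacement, which contradicts discreteness.

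To carry it back we must show that the rotation angle of $z$ stays small along the whole path. Section \ref{ss:flux} produces a summable sequence $\kappa(2^k)$, and Sections \ref{ss:generic} and \ref{ss:path} build the path. Section \ref{ss:angle} bounds the change of angle at scale $2^k$ by $C\kappa(2^k)$.

For $q\in N$ with lift $\tilde q$ we write
\[
v(q,s)=\frac{\Vol\,B_s(\tilde q)}{\Vol\,B_s(0^4)},\qquad n(q,s)=\#\{a\in\dZ:d(\tilde q,z^a\tilde q)\le s\}.
\]
By Bishop--Gromov, $\Vol\,B_s(\tilde q)\asymp n(q,s)\,\Vol\,B_s(q)$, and both $v$ and $n$ change by bounded factors when $s$ is doubled.

\subsection{The Bochner estimate}\label{ss:flux}

For large $t$, let $m(t)$ be the infimum of $\sup|\beta|$ over all closed and coclosed one-forms $\beta$ on $B_t(p)$ which represent the class dual to $z$. Integrating $\beta$ along loops gives
\begin{equation}\label{e:period}
|a|\le m(2t)\,d(\tilde q,z^a\tilde q)\qquad\text{if }q\in B_t(p)\text{ and }d(\tilde q,z^a\tilde q)\le t.
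\end{equation}
Corollary \ref{c:structure}(1) and Lemma \ref{l:cyclic}(2), applied to arbitrary sequences of scales, give $m(t)\lesssim n(p,t)/t$. Hence
\[
m(2t)\asymp m(t)\asymp n(p,t)/t .
\]
One should think of $1/m(t)$ as the translation length $\ell$ of the introduction, and of $t\,v(p,t)$ as a lower bound for $w$.

\begin{lemma}\label{l:sum}
The function $\kappa(t)=\big(t\,v(p,t)\,m(t)\big)^{-1}$ satisfies $\sum_k\kappa(2^k)<\infty$.
\end{lemma}

\begin{proof}
We first check that $N$ has no nonzero parallel one-form. Otherwise $\tM=\dR\times P^3$. Here $P$ contains no line, since $M$ does not have nonnegative sectional curvature. By \cite{Liu}, $P$ is compact or diffeomorphic to $\dR^3$, and $\dZ$ does not act on it properly and isometrically. So the image of $\Gamma_j$ in $\mathrm{Isom}(P)$ has compact abelian closure.

If $P\cong\dR^3$, the fixed set of this closure is nonempty and connected by Smith theory. These sets are decreasing totally geodesic submanifolds, so they stabilize. In either case $\Gamma$ has a bounded orbit in $P$. It then acts properly on $\dR$ and is finitely generated, which is false.

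So there is a compact connected smooth domain $\Omega\subset N$ which carries no nonzero parallel one-form and has a loop representing $z$ in its interior. By the Rellich theorem, $\int_\Omega|\beta|\lesssim\int_\Omega|\nabla\beta|$ for all one-forms $\beta$.

Let $\beta$ be a competitor for $m(2t)$. The Bochner formula and the refined Kato inequality give $\Delta|\beta|\ge|\nabla\beta|^2/(4|\beta|)$. Therefore
\[
\int_\Omega\Delta|\beta|\ \ge\ \frac{\big(\int_\Omega|\nabla\beta|\big)^2}{4\int_\Omega|\beta|}\ \gtrsim\ \int_\Omega|\beta|\ \gtrsim\ 1 ,
\]
where the last step uses that $\beta$ is harmonic with period one.

The Dirichlet Green function of $B_{2t}(p)$ is $\gtrsim t^2/\Vol\,B_t(p)$ on $B_t(p)\times\Omega$. Comparing it with the nonnegative superharmonic function $\sup|\beta|-|\beta|$ gives
\[
m(2t)-m(t)\ \gtrsim\ \frac{t^2}{\Vol\,B_t(p)}\ \asymp\ \kappa(t)\,m(t)^2 .
\]
Thus $\kappa(t)\lesssim1/m(t)-1/m(2t)$, and the sum telescopes.
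\end{proof}

\subsection{The noncollapsing scale at generic points}\label{ss:generic}

Given $v_0\in(0,1/2)$, define $w(q)$ by $v(q,w(q))=v_0$.

\begin{lemma}\label{l:generic}
Given $v_0,\delta>0$ there is $C$ with the following property for all large $t$. Let $S\subset B_{t/100}(\gamma(t))$ have relative volume at least $1/2$, and consist of midpoints of minimizing geodesics of length $\delta t$. Then some $q\in S$ satisfies, with $w=w(q)$,
\[
w\,m(t)\ge\frac1{C\kappa(t)},\qquad n(q,w)\ge\frac{w\,m(t)}C,\qquad v(q,Cw)\le v_0^2 .
\]
\end{lemma}

\begin{proof}
Suppose this fails along $t_i\to\infty$ with $C_i\to\infty$. We may then ignore factors which diverge slowly enough, and we absorb them in the sign $\gtrsim$.

Consider points $q$ and scales $s$ at which $S$ has relative volume bounded below, and
\begin{equation}\label{e:state}
s\,v(q,s)\gtrsim t\,v(p,t),\qquad n(q,s)\gtrsim s\,m(t).
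\end{equation}
This holds for $q=\gamma(t)$ and $s=t/100$. Blow up slowly at a regular point of the limit of $N$ where the limit of $S$ has positive density. This preserves \eqref{e:state}. By Corollary \ref{c:structure}(1) the limit of $\tM$ becomes $\dR^k\times\dR$, with $k=1$ or $2$, and the group translates the last factor.

Apply Lemma \ref{l:zoom} on $\tM$, using $k$ invariant harmonic coordinates and the function $u_i$ of Lemma \ref{l:cyclic} for the local group. At the new point and scale, the first inequality of \eqref{e:state} holds by item (3), since $k+1\le3$. The second holds by item (2), since the group changes only $u_i$, and changes it linearly. As $v\le1$, we get $n(q,s)\gtrsim s\,m(t)\gtrsim1/\kappa(t)\to\infty$.

The new limit is $\dR^{k+1}\times Z$. If it is three-dimensional, then $k=1$, and $Z$ is an interval by Corollary \ref{c:structure}(2). In this case we repeat the step once, now with $k=2$.

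We arrive at a scale $s$ satisfying \eqref{e:state} at which the limit is noncollapsed and has a nontrivial compact factor. Choose $q\in S$ converging to a regular point of it. Then $w(q)\asymp s$ and $v(q,C_iw(q))\to0$. So $q$ has all three properties, a contradiction.
\end{proof}

\subsection{The path}\label{ss:path}

Call a pair of points of $N$ \emph{$\delta$-good at scale $t$} if they are joined by a minimizing geodesic which avoids $B_{\delta t}(p)$ and remains minimizing when extended by $\delta t$ at both ends. By Bishop--Gromov, the proportion of pairs in $B_{Ct}(p)$ which are not $\delta$-good tends to zero with $\delta$, uniformly in $t$.

\subsubsection*{The end of the path}
Fix a small $\rho>0$, and rescale the ball of radius $\rho R_j$ near $y_0$ to have radius ten. By \eqref{e:mirror} and Lemma \ref{l:cyclic}, for large $j$ it carries a harmonic map $\Phi=(u_1,u_2,u_3)$ which is $\psi$-splitting, where $\psi\to0$ as $\rho\to0$. We can choose $\Phi$ so that the generator $g_0$ of the local group of $\Gamma_j$ acts by
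\[
u_1\circ g_0=-u_1,\qquad u_2\circ g_0=u_2,\qquad u_3\circ g_0=u_3+\text{const}.
\]
Counting orbit points shows that $z$ changes $u_3$ by $\asymp1/m(R_j)$ in the original units.

The function $|\Hess\,\Phi|$ descends to $N$, and its averages over corresponding balls of $N$ and $\tM$ are comparable \cite[Lemma 1.6]{KW}. Apply the segment inequality in $N$ to the square of its maximal function. We find a good pair $a,b$ with $u_1(a)<0<u_1(b)$ such that
\begin{equation}\label{e:hess}
\frac{r}{\Vol\,B_r(\tilde q)}\int_{B_r(\tilde q)}|\Hess\,\Phi|\le\psi'\sqrt r\qquad\text{for all }q\in[a,b],\ r\le1 .
\end{equation}
Here $\psi'\to0$ as $\rho\to0$. Summing over dyadic radii shows that $\Phi$ is almost splitting on all these balls. We fix $\rho$ accordingly, and let $q_j^*\in[a,b]$ be a zero of $u_1$.

\subsubsection*{The rest of the path}
Put $t_k=2^k$ and $B^k=B_{t_k/100}(\gamma(t_k))$, and choose $k(j)$ with $t_{k(j)}\asymp R_j$. We fix $\delta>0$, independent of $j$ and $k$, so that the following hold:
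\begin{itemize}
\item At least $9/10$ of the points of $B^k$ form a $\delta$-good pair with at least $9/10$ of the points of $B^{k+1}$. Let $S^k$ be the set of such points.
\item The pair $a,b$ above can be chosen $\delta$-good, and so that $a$ forms a $\delta$-good pair with at least $9/10$ of $B^{k(j)+1}$.
\end{itemize}
Let $C_0\ge2$ be the constant of Theorem \ref{t:CN} for these geodesics, and set $v_0=1/(2C_0^3)$.

Inductively choose $q_k\in S^k$ as in Lemma \ref{l:generic}, so that each pair $q_k,q_{k+1}$ is $\delta$-good. Write $w_k=w(q_k)$, so that $w_k\ll t_k$. The last inequality of Lemma \ref{l:generic} and Theorem \ref{t:CN} give $w_k\asymp w_{k+1}$.

We define a path $\mathcal P_j$ of pairs $(q,s)$, starting from $(q_{k_0},w_{k_0})$ for a large $k_0$ to be chosen. For $k_0\le k<k(j)$, its $k$-th piece moves $q$ along the geodesic from $q_k$ to $q_{k+1}$ with $s=w_k$, and then changes $s$ to $w_{k+1}$. The last piece keeps $s=w_{k(j)}$, and moves $q$ along three good geodesics: to a point of $B^{k(j)+1}$, then to $a$, and then to $q_j^*$.

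Apply Theorem \ref{t:CN} in both $N$ and $\tM$. On the $k$-th piece we get
\begin{equation}\label{e:tame}
c\le v(q,s)\le\tfrac12,\qquad n(q,s)\gtrsim s\,m(t_k)\gtrsim1/\kappa(t_k),
\end{equation}
with constants independent of $j$ and $k$. For $g\in\Gamma$ set
\[
\|g\|=\|g\|_{q,s}=s^{-1}\sup\{d(\xi,g\xi):\xi\in B_s(\tilde q)\}.
\]
Let $\epsilon_0=\epsilon_0(c)$ be as in Section \ref{ss:facts}(4).

\begin{lemma}\label{l:mirror}
At the endpoint $(q^*_j,s)$ of $\mathcal P_j$, the limit of $\tM$ as $j\to\infty$ is $\dR^3\times S^1$. Any elements $g_j\in A_j$ with $1\le g_j\le z^{a_j}$ and $a_j\lesssim s\,m(R_j)$ subconverge to a translation of $x_3$. The translation is trivial if $a_j=1$.
\end{lemma}

\begin{proof}
By \eqref{e:hess} and \eqref{e:tame}, the limit is noncollapsed, splits off $\dR^3$, and is not $\dR^4$. So it is $\dR^3\times S^1$, and $\Phi$ rescales to a linear isomorphism on $\dR^3$.

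At much larger scales $\tM$ is collapsed, so there $\Phi$ is a Gromov--Hausdorff approximation. Hence
\[
d(\tilde q^*_j,\cdot)\lesssim s+|\Phi-\Phi(\tilde q^*_j)|
\]
on a ball of radius $\asymp\rho R_j$. Let $h$ be an element of the local group with $1\le h\le z^{a_j}$. By Lemma \ref{l:cyclic}(1) it is close to the identity or to $\iota$ at scale $\rho R_j$. Since $u_1(\tilde q_j^*)=0$, the inequality above shows that $h$ moves $\tilde q_j^*$ by $O(s)$.

The limit of $g_0$ acts on $\dR^3$ by $\iota$. As $g_0$ preserves the orientation of $\tM$, its limit reflects $S^1$. The limit of $h$ commutes with this reflection, so its square acts trivially on $S^1$. Every $g_j$ is such a square. The last statement holds because $s\,m(R_j)\to\infty$.
\end{proof}

\subsection{The rotation angle}\label{ss:angle}

Write $\langle\theta\rangle$ for the distance from $\theta\in\dR$ to $\dZ$.

\begin{lemma}\label{l:model}
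Consider pairs $(q,s)$ on $k$-th pieces of the paths, with $k\to\infty$ and $\|z\|\to0$. Then the limit of $\tM$ at $\tilde q$ and scale $s$ is $\dR\times\dR\times\Sigma$, where $\Sigma$ is a sphere, a plane or a cylinder. There are $\alpha\to0$ and $\ell\asymp1/(s\,m(t_k))$ such that
\[
z^a=\big(\mathrm{id},\ \text{translation by }a\ell,\ \mathrm{rot}(a\alpha)\big)+o(1)\qquad\text{for }|a|\lesssim s\,m(t_k).
\]
Here either $\alpha=0$ and the last entry is the identity, or $\alpha\ge0$ and $\mathrm{rot}$ is an effective action of $\dR/\dZ$ on $\Sigma$ with
\[
C_1^{-1}\langle\theta\rangle\le\|\mathrm{rot}(\theta)\|\le C_1\langle\theta\rangle,\qquad C_1=C_1(c).
\]
\end{lemma}

\begin{proof}
Put $L=s\,m(t_k)\to\infty$, and let $U$ be the set of $a$ with $d(\tilde q,z^a\tilde q)\le s$. It is symmetric and contains $1$. By \eqref{e:period} and \eqref{e:tame}, it lies in $[-CL,CL]$ and has $\gtrsim L$ elements.

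Integers whose word lengths in $U$ differ by at least three give disjoint translates of $U$. Consecutive integers have word lengths differing by at most one. So all $a$ with $|a|\le L$ have uniformly bounded word length. Together with \eqref{e:period}, this shows that $z^a$ stays bounded exactly when $|a|\lesssim L$. Since $z\to\mathrm{id}$, the limit group $H$ is connected, and $a/L$ defines a homomorphism of $H$ onto $\dR$ with compact kernel.

The geodesic through $q$ shows that the limit is $\dR\times P$, where $P$ is a noncollapsed $\mathrm{RCD}(0,3)$ space and $H$ acts only on $P$. The theorem of \cite{CMS} holds for such spaces. Applied to the quotient of $P$ by a closed $\dZ\le H$, it shows that the universal cover of $P$ splits off a line. By \cite{LS}, $P$ is then an Alexandrov space of nonnegative curvature. Its isometry group is noncompact, so it splits off a line, and $P\ne\dR^3$ by \eqref{e:tame}.

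Hence $P=\dR\times\Sigma$, where $H$ translates $\dR$ and acts on $\Sigma$ through a compact connected abelian group. The surface $\Sigma$ is orientable, has no boundary, and is not a torus by Corollary \ref{c:structure}(2). So that group is trivial or a circle.

In the second case $\Sigma$ is a surface of revolution $dr^2+f(r)^2d\phi^2$, with $f$ concave and $|f'|\le1$. The two bounds on $v$ in \eqref{e:tame} bound the maximum of $f$ on the unit ball from below and from above. This gives $C_1$.

Finally, the rotation parameter of $z^a$ is additive in $a$ up to $o(1)$, and it moves in steps of size $o(1)$. It therefore lifts to an almost additive real function on an interval of integers, and such a function is uniformly close to a linear one.
\end{proof}

Fix $\epsilon>0$ much smaller than $\epsilon_0$ and $C_1^{-2}$. Let $L_k=c_0w_km(t_k)$, with $c_0$ so small that $L_k\ell<\epsilon/2$ in Lemma \ref{l:model}. By \eqref{e:tame} and Lemma \ref{l:sum},
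\begin{equation}\label{e:L}
\sum_k 1/L_k<\infty .
\end{equation}
We call $\alpha\in[0,\epsilon]$ an \emph{angle} at a pair $(q,s)$ of the $k$-th piece if
\[
C_1^{-1}\langle a\alpha\rangle-\epsilon<\|z^a\|<C_1\langle a\alpha\rangle+\epsilon\qquad\text{for all integers }0\le a\le L_k.
\]
This is an open condition on $(q,s)$.

\begin{lemma}\label{l:angle}
There are $\eta,C>0$ such that for all large $k$:
\begin{enumerate}
\item Every pair on the $k$-th piece with $\|z\|\le\eta$ has an angle. Any two angles at that pair differ by at most $C/L_k$.
\item Along any subarc of the $k$-th piece on which $\|z\|\le\eta$, any two angles differ by at most $C/L_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Existence follows from Lemma \ref{l:model} by contradiction. Let $\alpha\ge\alpha'$ be two angles and write $L=L_k$. We may assume that $L\alpha$ is large.

For $a\le L$, the inequality $\langle a\alpha\rangle\le\epsilon$ implies $\langle a\alpha'\rangle\le1/10$, and the same holds with $\alpha,\alpha'$ exchanged. Take for $a$ the integer nearest to $b/\alpha$. This gives $\langle b\alpha'/\alpha\rangle\le1/5$ for all integers $1\le b\le L\alpha-1$. So $\alpha'/\alpha$ is within $O(1/(L\alpha))$ of $0$ or of $1$. The first alternative is excluded by taking $a$ nearest to $1/(2\alpha)$. Hence $\alpha-\alpha'\lesssim1/L$.

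(2) Otherwise there are subarcs with $k\to\infty$ and $\|z\|\to0$ uniformly, along which the angle varies by $\Lambda/L$ with $\Lambda\to\infty$. We may assume that each subarc moves $q$ along one geodesic, or changes only $s$. Let $A=\min\{\Lambda,L\}^{1/2}$ and $d=\lfloor L/A\rfloor$.

By (1), the number $d\alpha$ is defined up to $O(1/A)$ and is continuous up to the same error. Its oscillation along the subarc tends to infinity. So there are two pairs, whose distance in the normalized parameter of the arc tends to zero, at which
\[
\langle d\alpha\rangle=O(1/A)\qquad\text{and}\qquad\langle d\alpha\rangle=A^{-1/2}+O(1/A),
\]
respectively. By (1), the numbers $\alpha$ given by Lemma \ref{l:model} at these pairs satisfy the same relations.

The element $z^d$ translates by $\asymp1/A$. At the first pair its rotation is of at most that size, so $\langle z^d\rangle$ converges to a one-parameter group. The limit of $\tM/\langle z^d\rangle$ at scale $s$ is then three-dimensional. At the second pair the rotation tends to zero but is much larger than the translation. So $\langle z^d\rangle$ converges to $\dR\times S^1$, and the limit of $\tM/\langle z^d\rangle$ is two-dimensional.

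However, our geodesic lifts to a minimizing geodesic of $\tM/\langle z^d\rangle$. By Theorem \ref{t:CN}, applied in that manifold, balls of equal radius in the two limits are isometric. If only $s$ changes, the two limits differ by a scaling. In both cases the dimensions agree, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:step4}}

By Section \ref{ss:facts}(4) and compactness, we may decrease $\eta$ so that the following holds at every pair on the paths:
\begin{equation}\label{e:gap}
\text{if }\|z\|\le\eta,\text{ then }\ \mu_j:=\max\{\|g\|:g\in A_j,\ 1\le g\le z\}\neq\epsilon_0/2 .
\end{equation}
Indeed, when $z\to\mathrm{id}$ the limits of these elements form a group. For the same reason there is an integer $J$ such that
\begin{equation}\label{e:escape}
\text{if }\|z^a\|\le2\epsilon\text{ for all }0\le a\le J,\text{ then }\|z\|\le\eta/2 .
\end{equation}
By \eqref{e:L} we can fix $k_0$ so large that $L_k\ge J$ for all $k\ge k_0$, and that $\sum_{k\ge k_0}1/L_k$ is as small as we like.

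Let $j$ be large. By Lemma \ref{l:mirror}, at the endpoint of $\mathcal P_j$ we have $\|z\|<\eta/2$ and $\mu_j<\epsilon_0/2$, and $0$ is an angle. Follow $\mathcal P_j$ backwards for as long as $\|z\|\le\eta$. Use Lemma \ref{l:angle}(2) on each piece, and Lemma \ref{l:angle}(1) where consecutive pieces meet. Every angle we encounter satisfies
\[
\alpha\le C'\sum_{k\ge k_0}1/L_k\le\frac{\epsilon}{C_1J}.
\]
So $\|z^a\|\le2\epsilon$ for all $a\le J$, and \eqref{e:escape} gives $\|z\|\le\eta/2$. By continuity, $\|z\|\le\eta/2$ on all of $\mathcal P_j$.

By \eqref{e:gap} and continuity, $\mu_j<\epsilon_0/2$ on all of $\mathcal P_j$. In particular, every $g\in A_j$ with $1\le g\le z$ moves the fixed point $\tilde q_{k_0}$ by at most $\epsilon_0w_{k_0}$. The number of these elements tends to infinity with $j$. This contradicts the properness of the action of $\Gamma$, and completes the proof of Theorem \ref{t:step4}. \qed

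\begin{thebibliography}{BNS2}

\bibitem[An]{Anderson} M.~T.~Anderson, \emph{On the topology of complete manifolds of nonnegative Ricci curvature}, Topology 29 (1990).

\bibitem[BD]{BD} E.~Bru\`e, Q.~Deng, \emph{Topology of two-dimensional collapsed spaces with lower Ricci bounds}, arXiv:2606.19189.

\bibitem[BNS1]{BNS7} E.~Bru\`e, A.~Naber, D.~Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025).

\bibitem[BNS2]{BNS6} E.~Bru\`e, A.~Naber, D.~Semola, \emph{Six dimensional counterexample to the Milnor conjecture}, arXiv:2311.12155.

\bibitem[CC]{CC} J.~Cheeger, T.~H.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996); \emph{On the structure of spaces with Ricci curvature bounded below I--III}, J. Differential Geom. 46 (1997), 54 (2000).

\bibitem[CG]{CG} J.~Cheeger, D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

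\bibitem[CN]{CN} T.~H.~Colding, A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem[CMS]{CMS} A.~Cucinotta, M.~Magnabosco, D.~Semola, \emph{New topological restrictions for spaces with nonnegative Ricci curvature}, arXiv:2601.14231.

\bibitem[Gi]{Gigli} N.~Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem[HH]{HH} H.~Huang, X.-T.~Huang, \emph{Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental groups of open $4$-manifolds}, arXiv:2502.03259.

\bibitem[KW]{KW} V.~Kapovitch, B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[Ki]{Kitabeppu} Y.~Kitabeppu, \emph{A sufficient condition to a regular set being of positive measure on RCD spaces}, Potential Anal. 51 (2019).

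\bibitem[KL]{KL} Y.~Kitabeppu, S.~Lakzian, \emph{Characterization of low dimensional $RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem[Li]{Liu} G.~Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).

\bibitem[LS]{LS} A.~Lytchak, S.~Stadler, \emph{Ricci curvature in dimension 2}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Mi]{Milnor} J.~Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968).

\bibitem[MW]{MW} A.~Mondino, G.~Wei, \emph{On the universal cover and the fundamental group of an $RCD^*(K,N)$-space}, J. Reine Angew. Math. 753 (2019).

\bibitem[Pa]{Pan} J.~Pan, \emph{A proof of Milnor conjecture in dimension 3}, J. Reine Angew. Math. 758 (2020); \emph{Nonnegative Ricci curvature, stability at infinity and finite generation of fundamental groups}, Geom. Topol. 23 (2019).

\bibitem[PR]{PR} J.~Pan, X.~Rong, \emph{Ricci curvature and isometric actions with scaling nonvanishing property}, arXiv:1808.02329.

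\bibitem[SZ]{SZ} J.~Santos-Rodr\'iguez, S.~Zamora, \emph{On fundamental groups of RCD spaces}, arXiv:2210.07275.

\bibitem[SS]{SS} Z.~Shen, C.~Sormani, \emph{The topology of open manifolds with nonnegative Ricci curvature}, Commun. Math. Anal., Conference 1 (2008).

\bibitem[Wi]{Wilking} B.~Wilking, \emph{On fundamental groups of manifolds of nonnegative curvature}, Differential Geom. Appl. 13 (2000).

\bibitem[WY]{WY} N.~Wu, Z.~Yan, \emph{Pr\"ufer $2$-group and Milnor's conjecture on fundamental groups}, arXiv:2608.15505.

\end{thebibliography}

\end{document}
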